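\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\oM}{\overline M}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}
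\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ccup}{cup}
\DeclareMathOperator{\ccap}{cap}

\title{Elliptic Double Affine Hecke Algebras and the\\ Derived Category of the Elliptic Garnier System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be the $2g$-dimensional moduli space of second-order symmetric elliptic difference equations with $2g+6$ simple singularities. We show that when the step is not torsion, the derived category of $M$ has a semiorthogonal decomposition into the derived categories of elliptic double affine Hecke algebras of type $C^\vee C_n$, for $n=g,g-2,g-4,\dots$. For arbitrary step, the derived category of the rank $g$ algebra is a Verdier quotient of that of $M$. This gives, for every $g$, a form of the geometric Langlands correspondence for difference equations proposed by Rains.
\end{abstract}

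\tableofcontents

\section{Introduction}

This paper grew out of a proposal at the end of \cite{R1}. Rains constructs there a family of algebras of difference operators intended to deform the Hilbert scheme of $g$ points on a rational surface. He observes that once a certain divisor is removed, the Hilbert scheme agrees in codimension~1 with a relative compactified Jacobian. He suggests that the Fourier--Mukai transforms of the Jacobian should survive deformation, and so give a geometric Langlands correspondence in which symmetric elliptic difference equations take the place of connections. For $g=1$ he had proved this in \cite{R2}. In higher dimension, the case he singles out is that of second-order equations with $2g+6$ singularities, whose moduli space $M$ is the phase space of the elliptic Garnier system \cite{OR}. Removing the divisor then has a simple algebraic meaning: one passes to the elliptic double affine Hecke algebra $\cH_g$ of type $C^\vee C_g$ with no $t$ parameter.

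We prove such a correspondence for every $g$. An equation $F$ is itself a module over $\cH_1$, and its $n$th symmetric power induces an $\cH_n$-module $\operatorname{Aut}_F$, the analogue of Drinfeld's automorphic sheaf \cite{Dr}. Given a complex $N$ of $\cH_n$-modules, the complexes $\RHom(\operatorname{Aut}_F,N)$ fit together, up to a shift and a twist, into a complex $L_nN$ on $M$. Our main result (Theorem~\ref{thm:main}) is that when the step $q$ is not torsion, this spectral transform is fully faithful for all $n\le g$, and gives a semiorthogonal decomposition
\[
D(M)=\bigl\langle D(\cH_g),\,D(\cH_{g-2}),\,D(\cH_{g-4}),\,\dots\bigr\rangle
\]
of the derived category of quasicoherent sheaves. The list ends with $\cH_1$ or with $\cH_0=\C$. For every $q$, torsion or not, $D(\cH_g)$ is a Verdier quotient of $D(M)$, by a functor taking the skyscraper sheaf at $F$ to $\operatorname{Aut}_F$. We ask only that the singularities be simple, satisfy the balancing condition needed for equations to exist, and exclude reducible equations.

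The shape of the answer can be guessed from the case $q=0$, though we make no use of this. There $M$ is a family of compactified Jacobians of hyperelliptic curves, and Arinkin's autoduality \cite{A2} applies. Separation of variables identifies the nonspecial line bundles of degree $g$ with the open part of the Hilbert scheme that $\cH_g$ describes. The special line bundles are stratified by the splitting type of their direct image on $\mathbb P^1$, and the $k$th stratum carries $g-2k$ separated variables. The decomposition is thus the counterpart of the Harder--Narasimhan stratification of $\operatorname{Bun}_2(\mathbb P^1)$ on the automorphic side of the usual correspondence.

The closest earlier results concern connections on $\mathbb P^1$. Arinkin \cite{A1} proved the correspondence for four singular points, and Arinkin and Fedorov \cite{AF} extended it to the confluent cases. For five points, Matsubara \cite{Mat} proved a vanishing theorem for tensor products of four tautological bundles and computed the cohomology of the structure sheaf. Corollaries~\ref{cor:O} and~\ref{cor:orth} are the elliptic analogues of those two statements in all dimensions. The link between separation of variables and Drinfeld's construction is explained in \cite{Fr}, and multiplicative versions of the correspondence are discussed in \cite{EP}. Our decomposition also resembles the decompositions of the derived categories of moduli of rank~2 bundles on a curve into symmetric powers of the curve \cite{TT,Te,XY}, whose kernels are again tensor powers of the universal object.

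The main obstacle is computing the cohomology of tautological bundles on $M$, which for non-torsion $q$ has no Hitchin map and turns out to have only constant functions. Our approach is to work on $M\times M$ instead. We show that the class of the diagonal, regarded as a morphism between $2g$th tensor powers of the universal equation, is a Pfaffian. Each term of the Pfaffian factors through a module that does not depend on the point of $M$. Integrating over a compactification then shows that, apart from boundary terms, the cohomology we want is a direct summand of an explicit sum over perfect matchings. The Demazure operators of $\cH_n$ kill the boundary terms and all but one orbit of matchings.

The Pfaffian identity is a lift of Markman's formula for the class of the diagonal in a moduli space of sheaves on a symplectic surface \cite{Mar}. The underlying computation with symmetric powers of an $\Ext$ complex is a Rankin--Selberg computation of the kind in \cite{Ly}. See \cite{ADM} for the related geometry on K3 surfaces, and \cite{Kr} for functors going in the opposite direction, from moduli spaces to symmetric powers.

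The sections are arranged as follows. Section~\ref{sec:alg} recalls the algebras and compares $\cH_n$ with its $t=0$ subalgebra. Section~\ref{sec:eq} introduces $M$ and proves the Pfaffian identity. Section~\ref{sec:comp} constructs the compactification and carries out the integration. Section~\ref{sec:main} states and proves the theorem.

Several parts of Rains's proposal remain open. We determine the pieces of $D(M)$, but we do not identify the category they glue to with the noncommutative $\operatorname{Proj}$ of one of his graded algebras. We treat only the balanced algebras, for which the dual side is commutative, whereas he hopes for equivalences throughout the family. Finally, we use the self-duality of rank~2 bundles, so equations of higher order will need a further idea.

\section{The Hecke algebras}\label{sec:alg}

We work over $\C$, extending scalars when we pass to a geometric point. Derived categories are unbounded and carry their dg enhancements. Tensor products and restrictions of complexes are derived, and a functor is \emph{continuous} if it preserves direct sums.

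Fix an elliptic curve $E$, a point $q\in E$ and an integer $g\ge1$. The infinite dihedral group $W=\langle r_0,r_1\rangle$ acts on $E$ by $r_0(z)=q-z$ and $r_1(z)=-z$. Let $\pi_i\colon E\to P_i\cong\mathbb P^1$ be the quotient by $r_i$. Fix also a reduced divisor $X=x_1+\dots+x_m$ disjoint from $r_0X$, where $m=2g+6$, and a line bundle $\cL=\sO_E(\Gamma)\subset\C(E)$. We assume throughout that
\begin{itemize}
\item[(A)] $\cL^2(-X)\in\pi_0^*\Pic(P_0)$;
\item[(B)] there is no divisor $0\le X'\le X$ with $\cL(-X')\in\pi_0^*\Pic(P_0)+\pi_1^*\Pic(P_1)$.
\end{itemize}
Condition (A) is the balancing condition. Given (A), condition (B) holds whenever no sum $\pm x_1\pm\dots\pm x_m$ is a multiple of $q$. The $x_j$ need not lie in distinct $W$-orbits.

Let $A_0\subset\C(E)[r_0]$ be the sheaf of operators preserving both $\cL$ and $\cL(-X)$, and let $A_1\subset\C(E)[r_1]$ be the sheaf of operators preserving $\sO_E$. These are rank~1 Hecke algebras in the sense of \cite[Section~4]{R1}. The quotients $A_0/\sO_E$ and $A_1/\sO_E$ are line bundles of degrees $4-m$ and $4$. Each $A_i$ is a hereditary order on $P_i$. It is locally the algebra of $2\times2$ matrices, except that at $\pi_0(x_j)$ the matrices in $A_0$ are triangular modulo the maximal ideal.

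Thus $A_0$ has a \emph{conjugate pair} of simple modules at each $\pi_0(x_j)$, both of length~1 over $\sO_E$. At every other point $A_i$ has one \emph{ordinary} simple module, of length~2. For $z\in E$, the module $A_i\otimes_{\sO_E}\sO_z$ is either ordinary or has a conjugate pair as its composition factors.

The group $W_n=W^n\rtimes S_n$ is the affine Weyl group of type $C_n$. Its simple reflections are $s_0$, acting as $r_0$ on $z_1$, the adjacent transpositions $s_1,\dots,s_{n-1}$, and $s_n$, acting as $r_1$ on $z_n$.

\begin{defn}
The sheaf algebra $\cH_n\subset\C(E^n)[W_n]$ is generated by $A_0$ acting in $z_1$, by $A_1$ acting in $z_n$, and, for $0<i<n$, by the operators in $\C(E^n)[s_i]$ that preserve $\sO_{E^n}$. We put $\cH=\cH_1$ and $\cH_0=\C$.
\end{defn}

This is the elliptic DAHA of \cite[Section~6]{R1}, with the parameters $X$ and the twist $\cL$ attached to $s_0$ and no parameters elsewhere. Replacing the middle rank~1 algebras by $\sO_{E^n}[s_i]$ gives the DAHA with $t=0$, namely
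\[
\cH_n^0=\cH^{\boxtimes n}\rtimes S_n\subset\cH_n .
\]
Modules are always quasicoherent on $E^n$.

We need the following facts from \cite[Sections~4--6]{R1}. They hold equally for $\cH_n^0$, and with left and right exchanged. For a proper subset $J$ of the simple reflections, let $\cH_J\subset\cH_n$ (resp.\ $\cH_J^0\subset\cH_n^0$) be generated by $\sO_{E^n}$ and the rank~1 algebras indexed by $J$. This is a sheaf of algebras on $E^n/W_J$, locally free of finite rank over $\sO_{E^n}$. The part of $\cH_n$ supported on a Bruhat interval $[\le w]$ is the product of the rank~1 algebras along any reduced word for $w$. For an $\cH_J$-module $N$, the filtration by length satisfies
\begin{equation}\label{eq:gr}
\operatorname{gr}\bigl(\cH_n\otimes_{\cH_J}N\bigr)=\bigoplus_{w\in W^J}\mathcal Z_w\otimes{}^wN ,
\end{equation}
where $W^J$ is the set of minimal coset representatives and $\mathcal Z_w$ is a line bundle depending only on $w$. In particular, $\cH_n$ is flat over $\cH_J$.

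\begin{lem}\label{lem:flat}
The algebra $\cH_J$ is locally projective over $\cH_J^0$ on either side, and $\cH_J\otimes_{\cH_J^0}\cH_J=\cH_J$.
\end{lem}

\begin{proof}
We have $\cH_J^0=(B_1\boxtimes\dots\boxtimes B_n)\rtimes(W_J\cap S_n)$, where each $B_j$ is $A_0$, $\sO_E$ or $A_1$. The tensor product is an order on a smooth $n$-fold, of global dimension $n$ at every closed point. A coherent module over such an order is locally projective as soon as it is locally free over the center \cite[Proposition~2.17]{IW}. Together with Maschke's theorem, this gives the first claim. It follows that $\cH_J\otimes_{\cH_J^0}\cH_J$ is torsion-free. The multiplication map is surjective and generically an isomorphism, so it is an isomorphism.
\end{proof}

An $\cH_J^0$-module $N$ therefore extends to $\cH_J$ in at most one way, and does so iff $N\to\cH_J\otimes_{\cH_J^0}N$ is an isomorphism. To pass from the finite parabolic subalgebras to the whole algebra, we use a version of Deodhar's complex \cite{De}.

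\begin{lem}\label{lem:deodhar}
Let $N$ be a sheaf with compatible $\cH_J$-module structures for all proper $J$. Then $N$ is an $\cH_n$-module, and it is resolved by the complex with terms $\bigoplus_{|J|=n-p}\cH_n\otimes_{\cH_J}N$, $0\le p\le n$, and the simplicial differential. The same holds for $\cH_n^0$.
\end{lem}

\begin{proof}
Filter the complex by length. If $w$ is not minimal in $wW_J$, then the operators supported on $[\le w]$ map to a lower step of the filtration of $\cH_n\otimes_{\cH_J}N$. So by \eqref{eq:gr}, the associated graded is a direct sum over $w\in W_n$. The summand for $w$ is $\mathcal Z_w\otimes{}^wN$ tensored with a complex having one basis vector for each proper $J$ contained in $\{s:ws>w\}$. For $w\ne1$ this set is proper, and it is nonempty since $W_n$ is infinite, so the summand is acyclic. For $w=1$ we get the chain complex of a simplex. Hence the only homology is $N$, in degree~0.
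\end{proof}

For $n=1$, this says that an $\cH$-module is just a sheaf with actions of $A_0$ and $A_1$, and that there is an exact sequence
\begin{equation}\label{eq:tree}
0\to\cH\otimes_{\sO_E}N\to(\cH\otimes_{A_0}N)\oplus(\cH\otimes_{A_1}N)\to N\to0 .
\end{equation}

\begin{prop}\label{prop:embed}
Restriction $D(\cH_n)\to D(\cH_n^0)$ is fully faithful. Its image consists of those $N$ such that $N\to\cH_J\otimes_{\cH_J^0}N$ is an isomorphism for every maximal proper $J$.
\end{prop}

\begin{proof}
Every object of $D(\cH_n)$ satisfies the condition, so it suffices to show that the condition makes the unit $N\to\cH_n\otimes_{\cH_n^0}N$ an isomorphism. By Lemma~\ref{lem:deodhar} for $\cH_n^0$, the target is computed by the finite complex of exact functors $\cH_n\otimes_{\cH_J^0}N$. We may thus assume that $N$ is a module. It then has compatible $\cH_J$-structures for all $J$, and the complex is the one in Lemma~\ref{lem:deodhar} for $\cH_n$.
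\end{proof}

We will regard $D(\cH_n)$ as a subcategory of $D(\cH_n^0)$. Note that $D(\cH)$ is compactly generated by the modules induced from line bundles. It follows that $D(\cH_n^0)$ is the category of $S_n$-equivariant objects in its $n$th tensor power, and that continuous endofunctors of $D(\cH)$ are given by bimodules. The tensor product of a right module and a left module will be taken to include global sections, so that it is a complex of vector spaces.

The balancing condition lets us identify left and right modules. By (A), there is a function $\vartheta$ whose divisor is $X-2\Gamma$ plus a pullback from $P_0$. Define an anti-involution $\iota$ of $\C(E)[W]$, trivial on $\C(E)$, by
\[
\iota(r_0)=-(\vartheta/{}^{r_0}\vartheta)\,r_0,\qquad\iota(r_1)=-r_1 .
\]
On $\C(E)[r_0]$ and $\C(E)[r_1]$, this is the adjoint for the pairings $\tr_{\pi_0}(uv\,\vartheta^{-1}dz)$ and $\tr_{\pi_1}(uv\,dz)$ respectively. The first pairing makes $\cL$ dual to $\cL(-X)$, up to a pullback from $P_0$, and the second makes $\sO_E$ self-dual. Thus $\iota$ preserves $A_0$, $A_1$ and $\cH$.

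Write $T^\iota$ for the right module corresponding to a left module $T$, and for $T,N\in D(\cH_n^0)$ put
\[
\langle T,N\rangle=(T^\iota\otimes\sgn)\otimes_{\cH_n^0}N .
\]
The bimodule $\cH$ becomes a left $\cH_2^0$-module, with the transposition acting by $\iota$. This action is trivial on the subsheaf $\sO_\Delta\subset\cH$ supported on the diagonal of $E^2$. We set
\[
\Pi=\cH[-1]\in D(\cH_2^0).
\]

\begin{lem}\label{lem:kill}
Let $T\in D(\cH_2^0)$ be one of the following:
\begin{itemize}
\item[\rm(i)] $\Pi$;
\item[\rm(ii)] $(\cH\otimes_{A_i}\sigma)^{\boxtimes2}$, with $\sigma$ simple;
\item[\rm(iii)] the module induced from $(\cH\otimes_{A_0}\sigma)\boxtimes(\cH\otimes_{A_0}\sigma')$, with $\sigma,\sigma'$ a conjugate pair.
\end{itemize}
Then $\langle\Ind(T\boxtimes T'),N\rangle=0$ for all $T'\in D(\cH^{\boxtimes(n-2)})$ and all $N\in D(\cH_n)$.
\end{lem}

\begin{proof}
Since $\cH_2\boxtimes\cH^{\boxtimes(n-2)}\subset\cH_n$, it suffices to show that $(T^\iota\otimes\sgn)\otimes_{\cH_2^0}\cH_2=0$. In each case $T$ is built from modules induced from some $T_0$ over $\cH_J^0=B^{\boxtimes2}\rtimes S_2$, with $B$ one of $\sO_E,A_0,A_1$. In case (i), the sequence \eqref{eq:tree} lets us take $T_0=B$. In the other cases $T_0$ is a subquotient of $(B\otimes\sO_z)^{\boxtimes2}$ for some $z$. Both $B$ and $(B\otimes\sO_z)^{\boxtimes2}$ are generated by a subsheaf that is killed by the ideal of the diagonal and fixed by the transposition $s$.

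After twisting by $\sgn$, a local section $u$ of that subsheaf satisfies $us=-u$ and $u\alpha=0$, where $\alpha$ is an anti-invariant local equation of the diagonal. The Demazure operator $\alpha^{-1}(1-s)$ lies in the rank~1 algebra for $s$, and
\[
u\otimes1=\tfrac12\,u\alpha\otimes\alpha^{-1}(1-s)=0 .
\]
So $-\otimes_{\cH_J^0}\cH_J$ kills the module generated by the subsheaf. By Lemma~\ref{lem:flat} this functor is exact, so it kills all subquotients too.
\end{proof}

\section{Difference equations}\label{sec:eq}

\begin{defn}
An \emph{equation} is an $\cH$-module $F$, of degree $0$ on $E$, that is locally free of rank~1 over both $A_0$ and $A_1$.
\end{defn}

Equivalently, an equation is given by rank~2 bundles $V_i$ on $P_i$, with $\deg V_1=0$, and an injection $F=\pi_1^*V_1\to\cL\otimes\pi_0^*V_0$ whose determinant has divisor $X$. The action of the translation $r_0r_1$ on the generic fiber is a symmetric second-order difference equation of step $q$, as in \cite{OR,R2}.

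The dual $F^*=\mathcal Hom(F,\omega_E)$ is a right $\cH$-module, since its direct image on $P_i$ is $\mathcal Hom(\pi_{i*}F,\omega_{P_i})$.

\begin{lem}\label{lem:basic}
Equations exist, form a bounded family, and have no submodules of rank~$1$. Each has trivial determinant, and a trivialization gives an isomorphism $F^\iota\cong F^*$.
\end{lem}

\begin{proof}
By (A), we may write $\sO(X)=V\otimes V'$, where $V$ and $V'$ are twists of $\cL$ by pullbacks from $P_0$ and their degrees differ by at most $2$. Let $Q=\pi_1^*\sO(1)$. Since $m\ge8$, the bundles $V\otimes Q^{-1}$ and $V'\otimes Q^{-1}$ have sections with no common zero. Taking the determinant against this pair gives a surjection $(V\oplus V')\otimes Q\to\sO(X)$ with kernel $Q^2$, which is therefore surjective on global sections. So there is a map $Q\oplus Q^{-1}\to V\oplus V'$ whose determinant has divisor $X$.

An invertible sheaf is an $A_1$-module only if it is pulled back from $P_1$, and an $A_0$-module only if it is a pullback from $P_0$ tensored with some $\cL(-X')$. By (B) it cannot be both. Thus for any line subbundle $L\subset F$, one of the maps $(A_i/\sO_E)\otimes L\to F/L$ is nonzero. This gives $2\deg L\le m-4$, and hence boundedness.

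The bundle $\det F=\pi_1^*\det V_1$ is trivial, so $F$ has an $r_1$-invariant alternating form $(\,,)$. If $u,v$ is an $r_0$-invariant basis of the generic fiber, the divisor of $(u,v)$ is $2\Gamma-X$ plus a pullback from $P_0$. So $\vartheta\cdot(\,,)$ is $r_0$-invariant. By the description of $\iota$ as an adjoint, $u\mapsto(u,\cdot)\,dz$ is then an isomorphism $F^\iota\to F^*$.
\end{proof}

\begin{lem}\label{lem:dual}
For an equation $F$ and $T\in D(\cH)$, there are natural isomorphisms
\[
\RHom(F,T)\cong F^*\otimes_\cH T[-1],\qquad\RHom(T,F)\cong(F^*\otimes_\cH T[1])^\vee .
\]
In other words, $F^*[-1]\otimes_\cH-$ and $F^*[1]\otimes_\cH-$ are the right and left adjoints of $F\otimes-$. The same holds in families.
\end{lem}

\begin{proof}
Put $U_i=\RHom_{A_i}(F,T)$, $Z=\RHom_{\sO_E}(F,T)$ and $Q_i=F^*\otimes_{A_i}T$, and use $dz$ to identify $Z$ with $F^*\otimes_{\sO_E}T$. By \eqref{eq:tree}, $\RHom(F,T)$ is the fiber of $U_0\oplus U_1\to Z$, and $F^*\otimes_\cH T[-1]$ is the fiber of $Z\to Q_0\oplus Q_1$.

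We claim that $U_i\to Z\to Q_i$ is an exact triangle. As $F$ is locally projective, it suffices to check the corresponding sequence of sheaves when $T=A_i$. There the first map is a saturated inclusion, and the second is a surjection onto a torsion-free sheaf. The sequence is generically exact because $dz$ is anti-invariant, so it is exact. Both fibers thus agree with the fiber of $U_0\to Q_1$, which proves the first formula.

For $T=F$, the compatible trace maps on $E$, $P_0$ and $P_1$ give a map $F^*\otimes_\cH F\to\C[-1]$. This induces a natural map from the left side of the second formula to the right. It is Serre duality on $E$ when $T$ is induced from a line bundle, so it is always an isomorphism. Each step works over a base.
\end{proof}

In particular, equations are compact objects, and $\Ext^i(F,F')$ is dual to $\Ext^{2-i}(F',F)$. By Lemma~\ref{lem:basic}, a nonzero map between equations is an isomorphism. The Euler characteristics of $U_0$, $U_1$ and $Z$ for $T=F'$ are $4-m$, $4$ and $0$, so $\chi(F,F')=2-2g$. The dimensions of $\Hom$, $\Ext^1$ and $\Ext^2$ are therefore
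\[
(1,\,2g,\,1)\quad\text{if }F\cong F',\qquad\qquad(0,\,2g-2,\,0)\quad\text{otherwise}.
\]

Let $\cM$ be the stack of equations with trivialized determinant. It is a fiber product of smooth stacks: we choose an $A_0$-module and an $A_1$-module, each with fixed determinant, and identify the underlying $\mathrm{SL}_2$-bundles on $E$. Its deformations are thus controlled by the traceless part of $\RHom(F,F)$. The scalar part is the fiber of $\RG(\sO_{P_0})\oplus\RG(\sO_{P_1})\to\RG(\sO_E)$, which accounts for all of $\Hom$ and $\Ext^2$. So $\cM$ is smooth, with tangent space $\Ext^1(F,F)$.

It follows that $\cM$ is a $\mu_2$-gerbe over a smooth algebraic space $M$ of finite type and dimension $2g$. This space is separated, since nonzero maps between equations are isomorphisms. We write $F$ also for the universal equation on $\cM$. If $\sigma$ is a right module belonging to a conjugate pair, then $\lambda=\sigma\otimes_{A_0}F$ is a line bundle on $\cM$ of odd weight. So $D(\cM)=D_+\oplus D_-$ according to weight, and each summand is equivalent to $D(M)$.

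The unit and counit of the two adjunctions in Lemma~\ref{lem:dual} are bimodule maps $\cH\to F\boxtimes F^*[1]$ and $F\boxtimes F^*[-1]\to\cH$. Using $\iota$, we regard them as maps of $\cH^{\boxtimes2}$-modules over $\cM$,
\[
\ccup\colon\Pi\to F\boxtimes F,\qquad\ccap\colon F\boxtimes F\to\Pi[2].
\]
On $\cM\times\cM$, with its two universal equations $F$ and $F'$, let $K$ be the perfect complex $\RHom(F,F')$. The composition $\gamma=\ccup_{F'}\circ\ccap_F$ is a class in $H^2(K\otimes K)$.

\begin{lem}\label{lem:gamma}
The map $\ccup$ is $S_2$-equivariant. At every point of $\cM\times\cM$, the component of $\gamma$ in $\Ext^1(F,F')^{\otimes2}$ is alternating and nondegenerate.
\end{lem}

\begin{proof}
By adjunction $\Hom(\Pi,F\boxtimes F)=\End(F)$, so at each point the transposition multiplies $\ccup$ by a scalar. We can find the scalar by restricting to $\sO_\Delta\subset\cH$. The restriction is the class in $\Ext^1(\sO_\Delta,F\boxtimes F)=H^0(N_\Delta\otimes F\otimes F)$ corresponding to the identity of $F$. It lies in $N_\Delta\otimes\wedge^2F$, where the transposition acts as $(-1)^2$.

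The duality between $\RHom(T,F)$ and $\RHom(F,T)[2]$ is natural in $T$, so it has the form $\tau(\phi\psi)$ for a nonzero functional $\tau$ on $\Ext^2(F,F)$. As a natural transformation, $\gamma$ is the map
\[
F\otimes\RHom(F,T)\to T\to F'\otimes\RHom(T,F')^\vee
\]
given by composing morphisms $F\to T\to F'$. As an element of $\Ext^*(F,F')\otimes\Ext^*(F',F)$, it is therefore the inverse of the pairing defined by $\tau$.

The isomorphisms $F^*\cong F^\iota$ and $F'^*\cong F'^\iota$ identify the second factor with the first, by the adjoint $\dagger$ for the alternating forms. So up to sign, the component in question is inverse to the nondegenerate form $\tau(\psi^\dagger\phi)$ on $\Ext^1(F,F')$. Now $(\psi^\dagger\phi)^\dagger=-\phi^\dagger\psi$, and $\dagger$ fixes $\Ext^2(F,F)$, which lies in the scalar part. Hence the form is alternating.
\end{proof}

Let $\eta\in H^2(\Sym^2K)$ be the symmetrization of $\gamma$. Symmetric powers of complexes are taken with Koszul signs, so that $\Sym^nK=\RHom_{\cH_n^0}(F^{\boxtimes n},F'^{\boxtimes n})$. The family $G=F^{\boxtimes2g}$ has even weight, so it descends to $M$. On $M\times M$, restriction to the diagonal followed by the Gysin map gives an equivariant morphism
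\[
\delta\colon p_1^*G\to\Delta_*G\to p_1^*\omega_M\otimes p_2^*G[2g].
\]

\begin{prop}\label{prop:pf}
\begin{itemize}
\item[\rm(a)] We have $\delta=p_1^*v\cdot\eta^g$ for some $v\in H^0(M,\omega_M)$.
\item[\rm(b)] The cone of $\eta\colon\Sym^{g-2}K[-2]\to\Sym^gK$ has nonzero fiber precisely at the points of the diagonal. $($For $g=1$, the source is $0$.$)$
\end{itemize}
\end{prop}

\begin{proof}
Away from the diagonal, $K$ is a vector bundle of rank $2g-2$ placed in degree~1, and $\eta$ is a symplectic form on its dual. So $\Sym^{2g}K$ vanishes there, and $\eta\colon\wedge^{g-2}\to\wedge^g$ is an isomorphism. At a point of the diagonal, the fibers of $\Sym^{g-2}K$ and $\Sym^gK$ have different total dimensions. This proves (b).

Near a point of the diagonal, we may represent $K$ by a complex $\sO e\to V\to\sO f$ in degrees $0,1,2$, with $V$ of rank $2g$ and with differentials vanishing at the point. The first differential is a section $s$ of $V$. It vanishes precisely where $\Hom(F,F')\ne0$, and its derivative along the second factor is the Kodaira--Spencer isomorphism. So $s$ cuts out the diagonal transversally.

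Filter $\Sym^{2g}K$ by powers of $f$. The $b$th subquotient is the Koszul complex of $s$, truncated at $\wedge^{2g-b}V$, and its only cohomology is in degree $2g+b$. Hence $\Sym^{2g}K$ has no cohomology sheaves below degree $2g$, and the one in degree $2g$ embeds in $\wedge^{2g}V|_\Delta$. By Lemma~\ref{lem:gamma}, the image of $\eta^g$ at the chosen point is a nonzero Pfaffian. This cohomology sheaf is therefore globally isomorphic to the structure sheaf of the diagonal, with generator $\eta^g$. Thus
\[
H^{2g}(M\times M,\;p_1^*\omega_M\otimes\Sym^{2g}K)=H^0(M,\omega_M)\cdot\eta^g ,
\]
and $\delta$ lies in this space.
\end{proof}

\section{Compactification}\label{sec:comp}

To use Proposition~\ref{prop:pf} we must integrate over $M$, so we need to know how equations degenerate. The natural thing to relax is the identification of the two module structures.

A \emph{triple} $(N_0,N_1,B)$ consists of locally free $A_i$-modules $N_i$ of rank~1 over $A_i$ and degree~0 on $E$, together with an $\sO_E$-linear map $B\colon N_0\to N_1$. Both determinants are trivial, so either $B$ is an isomorphism, in which case we have an equation, or $\det B=0$. The triple is \emph{stable} if $\ker B$ contains no nonzero $A_0$-submodule and $\im B$ lies in no $A_1$-submodule of rank~1 on $E$. To any family of triples we attach the compact family of $\cH$-complexes
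\[
\cF=\operatorname{cone}\bigl(\cH\otimes_{\sO_E}N_0\to(\cH\otimes_{A_0}N_0)\oplus(\cH\otimes_{A_1}N_1)\bigr).
\]
By \eqref{eq:tree}, this is the corresponding equation wherever $B$ is invertible.

\begin{lem}\label{lem:bdry}
For a stable triple with $\det B=0$, the complex $\cF$ is a module with a finite filtration whose subquotients have the form $\cH\otimes_{A_i}\sigma$, with $\sigma$ simple. The $\sigma$ that are not ordinary can be grouped into conjugate pairs, and the number of such pairs plus the number of ordinary $\sigma$ is $g-1$.
\end{lem}

\begin{proof}
The sheaves $L=\im B$ and $L'=\ker B$ are line bundles, of degrees $\ell$ and $-\ell$ say. By stability, $A_0\otimes L'\to N_0$ and $A_1\otimes L\to N_1$ are injective. Their cokernels $\tau_0$ and $\tau_1$ have lengths $2\ell+m-4$ and $-2\ell-4$ over $\sO_E$, for a total of $2g-2$. Near $\pi_0(x_j)$, we have $\tau_0\cong A_0/A_0a$ for some $a$. The multiplicity in it of either member of the conjugate pair is the valuation of $\det a$.

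The complex defining $\cF$ has the acyclic subcomplex $\cH\otimes_{\sO_E}L'\to\cH\otimes_{A_0}(A_0\otimes L')$, with quotient
\[
\cH\otimes_{A_1}(A_1\otimes L)\to(\cH\otimes_{A_0}\tau_0)\oplus(\cH\otimes_{A_1}N_1).
\]
Hence $\cF$ is an extension of $\cH\otimes_{A_1}\tau_1$ by $\cH\otimes_{A_0}\tau_0$.
\end{proof}

\begin{prop}\label{prop:proper}
There is a smooth proper algebraic space $\oM$ containing $M$ as the complement of a Cartier divisor $\partial$, and a family of stable triples on $\oM$ that restricts to $F\otimes\lambda^{-1}$ on $M$ and has $\det B=0$ along $\partial$.
\end{prop}

\begin{proof}
Stability is an open condition: it says that $N_0\to\mathcal Hom_{\sO_E}(A_0,N_1)$ is injective and that $A_1\otimes N_0\to N_1$ is generically surjective. Stable triples are bounded, by Lemma~\ref{lem:basic} and the lengths computed above.

We claim that a nonzero morphism of stable triples is an isomorphism. Consider a pair of submodules compatible with $B$, of ranks $(\rho_0,\rho_1)$ on $E$. Stability says that $\rho_0\le\rho_1$. The ranks $(1,1)$ cannot occur. Indeed, $B$ would be nonzero on both the subobject and its torsion-free quotient, hence invertible, contrary to Lemma~\ref{lem:basic}. Applying this to the kernel and image of our morphism, we see that the image has ranks $(2,2)$. As the degrees agree, the claim follows.

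Trivializing the line $\sigma\otimes_{A_0}N_0$ thus turns the stack of stable triples into an algebraic space of finite type, in which $M$ is the locus $\det B\ne0$. This space is separated. Indeed, an isomorphism between the generic fibers of two families over a discrete valuation ring can be scaled to extend and be nonzero on the special fiber.

To see that the closure of $M$ is proper, we argue as in \cite{La}. Given an equation over the fraction field of a discrete valuation ring, extend $N_0$ and $N_1$ separately over the ring, in such a way that $B$ extends. This is possible because vector bundles on $\mathbb P^1$, and lines in their fibers, extend. Choose the extensions so as to minimize the valuation of $\det B$. If on the special fiber $\ker B$ contained a nonzero saturated $A_0$-submodule, we could enlarge $N_0$ by the elementary modification along it. Then $B$ would still extend, and the valuation would drop. If $\im B$ lay in a saturated $A_1$-submodule of rank~1, we could shrink $N_1$ in the same way. So the special fiber is stable.

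We obtain $\oM$ by resolving the singularities of the closure of $M$.
\end{proof}

We can now integrate. Define objects of $D(\cH_{2g}^0)$ by
\[
P=\RG(M,F^{\boxtimes2g}),\qquad\Pi_g=\Ind_{S_2\wr S_g}^{S_{2g}}\Pi^{\boxtimes g}.
\]
Thus $\Pi_g$ is a direct sum over the perfect matchings of the $2g$ variables, with a factor $\Pi$ for each edge. Since $\ccup$ is equivariant, it induces a map $a\colon\Pi_g\to P$.

\begin{prop}\label{prop:split}
Let $\Theta$ be a continuous functor on $D(\cH_{2g}^0)$ such that $\Theta(\cF_b^{\boxtimes2g})=0$ for every geometric point $b$ of $\partial$. Then $\Theta(a)$ has a right inverse, natural in $\Theta$.
\end{prop}

\begin{proof}
The determinant of $N_1$ is the pullback of a line bundle $\Lambda$ on $\oM$, and $\cG=\cF^{\boxtimes2g}\otimes\Lambda^{-g}$ is a compact family extending $G$. Put $P_l=\RG(\oM,\cG(-l\partial))$. By hypothesis, $\Theta(\cG)$ restricts to $0$ on $\partial$, so $\Theta$ takes the restriction map $P_l\to P$ to an isomorphism. It therefore suffices to show that for some $l$, independent of $\Theta$, the map $P_l\to P$ factors through $a$.

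By Proposition~\ref{prop:pf}(a), $\delta$ is a composition
\[
p_1^*G\longrightarrow\Pi_g\otimes p_1^*\omega_M[2g]\longrightarrow p_1^*\omega_M\otimes p_2^*G[2g].
\]
The first map is pulled back from the first factor, and is $v$ times the symmetrization of $\ccap^{\boxtimes g}$. The second is induced by $\ccup$ on the second factor.

Since $\cG$ is compact, the first map extends to $\cG(-l\partial)\to\Pi_g\otimes\omega_{\oM}[2g]$ for $l\gg0$. The map $\delta$ itself extends to $\oM\times M$, because the graph of $M\to\oM$ is closed. We thus have two maps
\[
p_1^*\cG(-l\partial)\to p_1^*\omega_{\oM}\otimes p_2^*G[2g]
\]
on $\oM\times M$ that agree on $M\times M$. By compactness again, they agree after we increase $l$.

Now push forward to $M$ and compose with the trace $H^{2g}(\oM,\omega_{\oM})\to\C$. (The trace may be defined by pulling back to a projective birational model.) The class of a point has trace~1, so the extension of $\delta$ gives the restriction map $P_l\otimes\sO_M\to G$. The other map gives a composition $P_l\otimes\sO_M\to\Pi_g\otimes\sO_M\to G$, whose first arrow is pulled back from a point and whose second is induced by $\ccup$. By adjunction, this is the desired factorization.
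\end{proof}

\section{The spectral decomposition}\label{sec:main}

For $N\in D(\cH_n^0)$ and $G\in D(\cM)$ (from now on an arbitrary object), define
\[
L_nN=\RHom_{\cH_n^0}(F^{\boxtimes n},N)[2n]\in D(\cM),\qquad R_nG=\RG(\cM,F^{\boxtimes n}\otimes G)\in D(\cH_n^0).
\]
By Lemma~\ref{lem:dual}, $L_nN=\langle F^{\boxtimes n},N\rangle[n]$, and $L_n$ is left adjoint to $R_n$. Both functors are continuous, and $L_nN$ has weight $(-1)^n$. If $N\in D(\cH_n)$, the fiber of $L_nN$ at an equation $F$ is $\RHom_{\cH_n}(\operatorname{Aut}_F,N)[2n]$, where
\[
\operatorname{Aut}_F=\cH_n\otimes_{\cH_n^0}F^{\boxtimes n}.
\]
This section is devoted to the following result. Let $\epsilon=(-1)^g$, and recall that $D_\epsilon\cong D(M)$.

\begin{thm}\label{thm:main}
Assume {\rm(A)} and {\rm(B)}.
\begin{itemize}
\item[\rm(a)] If $q$ is not torsion, then $L_n\colon D(\cH_n)\to D(\cM)$ is fully faithful for $0\le n\le g$, and there is a semiorthogonal decomposition
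\[
D_\epsilon=\bigl\langle L_gD(\cH_g),\,L_{g-2}D(\cH_{g-2}),\,L_{g-4}D(\cH_{g-4}),\,\dots\bigr\rangle .
\]
That is, there are no morphisms from a later piece to an earlier one, and every object has a finite filtration with subquotients in these pieces.
\item[\rm(b)] For arbitrary $q$, the functor $L_g\colon D(\cH_g)\to D_\epsilon$ is fully faithful, with image the objects killed by $R_n$ for all $n<g$. Its left adjoint is a Verdier quotient functor, preserves compact objects, and takes the skyscraper sheaf at $F$ to $\operatorname{Aut}_F$.
\end{itemize}
\end{thm}

We record two consequences before turning to the proof. The first is just the case $n=0$ of part (a).

\begin{cor}\label{cor:O}
If $q$ is not torsion, then $\RG(M,\sO_M)=\C$.
\end{cor}

\begin{cor}\label{cor:orth}
Suppose $q$ is not torsion. If $1\le k\le2g$ and $z_1,\dots,z_k\in E$ lie in distinct $W$-orbits, then $\RG(\cM,F_{z_1}\otimes\dots\otimes F_{z_k})=0$.
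\end{cor}

\begin{proof}
For odd $k$ the bundle has odd weight, so let $k=2n$. Let $N$ and $N'$ be the $\cH_n^0$-modules induced from the points $(z_1,\dots,z_n)$ and $(z_{n+1},\dots,z_{2n})$. Each $\cH_J$ agrees with $\cH_J^0$ near their supports, so they are $\cH_n$-modules by Proposition~\ref{prop:embed}. Up to a common shift, $L_nN$ and $L_nN'$ are the self-dual bundles $F_{z_1}\otimes\dots\otimes F_{z_n}$ and $F_{z_{n+1}}\otimes\dots\otimes F_{z_{2n}}$. The cohomology in question is thus $\RHom(N,N')$, which vanishes because the first point is not in the support of $N'$.
\end{proof}

The proof of the theorem has three steps, of which the first is the orthogonality relation.

\begin{prop}\label{prop:orth}
Let $n'\le n\le g$ with $n'\equiv n\pmod2$, and let $N\in D(\cH_n)$. If $n'<n$, then $R_{n'}L_nN=0$. If $n=g$ or $q$ is not torsion, then the unit $N\to R_nL_nN$ is an isomorphism.
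\end{prop}

\begin{proof}
Put $r=g-(n+n')/2$, so that $r\ge g-n$. Choose $y_1,\dots,y_r\in E$ whose $W$-orbits are distinct and contain neither a point of $X$ nor a fixed point of $r_0$ or $r_1$. Let $\sO_{\vec y}$ be the sheaf of rational functions on $E^n$ with poles only along the hypersurfaces $z_i\in Wy_j$. Let $\cD_{\vec y}\subset D(\cH_n)$ be the localizing subcategory generated by the modules induced from $\mathcal V\otimes\sO_{\vec y}$, with $\mathcal V$ a line bundle. By \eqref{eq:gr}, its objects restrict to $0$ on those hypersurfaces.

If we make $n+1$ choices of $\vec y$ with disjoint orbits, then every point of $E^n$ avoids the hypersurfaces of at least one choice. The \v Cech complex then shows that the categories $\cD_{\vec y}$ generate $D(\cH_n)$. We may thus fix $\vec y$ and assume $N\in\cD_{\vec y}$.

Divide the $2g$ variables into $n'$ \emph{free} variables, $n$ \emph{bound} variables, and $r$ pairs. Define $\Theta_N\colon D(\cH_{2g}^0)\to D(\cH_{n'}^0)$ as follows. In the $j$th pair, take the fiber at $(y_j,y_j)$ and then its anti-invariant part. In the bound variables, apply $\langle-,N\rangle[n]$. Since $\wedge^2F_{y_j}=\sO_\cM$, we have
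\[
\Theta_N(P)=R_{n'}L_nN .
\]

We first check that $\Theta_N$ kills $\cF_b^{\boxtimes2g}$ for $b\in\partial$. Let $T_1,T_2,\dots$ be the subquotients of $\cF_b$ given by Lemma~\ref{lem:bdry}. Each is supported on a single $W$-orbit. If none is supported on $Wy_j$, then the fiber of $\cF_b$ at $y_j$ vanishes and we are done. So we may assume that each of the $r$ orbits supports some $T_k$, necessarily coming from an ordinary simple module.

In the bound variables, $\cF_b^{\boxtimes n}$ has an equivariant filtration whose subquotients are induced from $\boxtimes_kT_k^{\boxtimes a_k}$, with $\sum_ka_k=n$. By Lemma~\ref{lem:kill}, such a term pairs to zero with $N$ if some $a_k\ge2$, or if two conjugate simple modules both occur. It also pairs to zero if it involves a $T_k$ supported on some $Wy_j$, since $N\in\cD_{\vec y}$. A term avoiding all three has $\sum_ka_k\le g-1-r<n$, so there is none.

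Proposition~\ref{prop:split} now makes $R_{n'}L_nN$ a natural retract of $\Theta_N(\Pi_g)$, which we compute matching by matching. The matchings with an edge between two bound variables contribute $0$, by Lemma~\ref{lem:kill}(i). So do those with an edge from a bound variable to a paired variable, since $N\in\cD_{\vec y}$. Thus every bound variable must be matched with a free variable. This is impossible if $n'<n$, which proves the first claim.

If $n'=n$, the paired variables must be matched among themselves. The fiber of $\Pi$ at $(y_i,y_j)$ vanishes for $i\ne j$, so each pair must be an edge. If there are any pairs, then $n<g$, so $q$ is not torsion and $y_j$ has trivial stabilizer in $W$. The fiber of $\cH$ at $(y_j,y_j)$ is then that of $\sO_\Delta$. Its anti-invariant part is the conormal line in degree $-1$, so the anti-invariant part of the fiber of $\Pi$ is $\C$. The matchings between free and bound variables add up to the bimodule $\cH_n^0\otimes\sgn[-n]$. Hence $\Theta_N(\Pi_g)\cong N$.

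We thus have natural maps $\alpha\colon N\to R_nL_nN$ and $\beta\colon R_nL_nN\to N$ on $\cD_{\vec y}$, with $\alpha\beta=1$. Consider the idempotent $\beta\alpha$ on the object $N_{\rm gen}=\C(E^n)[W_n]$. It commutes with left and right multiplication, so it is a central element. A central element is supported on the elements of $W_n$ that act trivially on $E^n$. These lie in the translation lattice, whose twisted group algebra is a domain, so $\beta\alpha$ is $0$ or $1$.

Up to a shift, $L_nN_{\rm gen}$ is the fiber of $(F^*)^{\boxtimes n}$ at the generic point of $E^n$, which is nonzero since $M$ is nonempty. By adjunction $R_nL_nN_{\rm gen}\ne0$, so $\beta\alpha=1$ on $N_{\rm gen}$. The generators of $\cD_{\vec y}$ embed in $N_{\rm gen}$, so $\alpha$ is an isomorphism on them, and hence on all of $\cD_{\vec y}$.

The monad $R_nL_n$ on $\cD_{\vec y}$ is therefore isomorphic to the identity functor. Its unit and multiplication become endomorphisms of the identity functor, so they commute. One is a left inverse of the other, so the unit is invertible.
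\end{proof}

The second step is that the first nonvanishing $R_nG$ automatically admits Demazure operators.

\begin{prop}\label{prop:first}
Suppose that $R_{n'}G=0$ for all $n'<n$ with $n'\equiv n\pmod2$. Then $R_nG\in D(\cH_n)$.
\end{prop}

\begin{proof}
Put $N=R_nG$ and fix a maximal $J$, so that $\cH_J^0=(A_0^{\boxtimes a}\rtimes S_a)\boxtimes(A_1^{\boxtimes b}\rtimes S_b)$ with $a+b=n$. In this proof, $\otimes$ between a right and a left module over $\cH_J^0$ is taken over that algebra. Let $Y$ be a simple right $\cH_J^0$-module at a geometric point of $E^n/W_J$. We claim that
\begin{equation}\label{eq:claim}
Y\otimes\cH_J=0\quad\Longrightarrow\quad Y\otimes N=0 .
\end{equation}

By Clifford theory, $Y$ is induced from $\boxtimes_k(\sigma_k^{\boxtimes a_k}\otimes\rho_k)$. Here the $\sigma_k$ are distinct simple right modules over $A_0$ or $A_1$, and $\rho_k$ is an irreducible representation of $S_{a_k}$. Then $Y\otimes F^{\boxtimes n}$ is the tensor product of the Schur functors $\mathbb S_{\rho_k}$ of the bundles $\sigma_k\otimes_{A_i}F$ on $\cM$. For an ordinary $\sigma_k$, this bundle is some $F_z$, of rank~2 with trivial determinant. For a conjugate pair, the two bundles are the subquotients of a filtration of $F_{x_j}$, so they are mutually inverse line bundles.

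Suppose that some $\rho_k$ is nontrivial, or that both members of a conjugate pair occur. Then $Y\otimes F^{\boxtimes n}$ is either $0$ or a direct summand of a tensor product of $n'$ bundles of the form $\sigma\otimes_{A_i}F$, with $n'<n$ of the same parity. Since $R_{n'}G=0$, we get $Y\otimes N=0$.

In the remaining case, choose $X'\le X$ so that $\sigma_k\otimes_{A_0}\cL(-X')\ne0$ for all the $A_0$-modules $\sigma_k$. The line bundle $\mathcal P=\cL(-X')^{\boxtimes a}\boxtimes\sO_E^{\boxtimes b}$ is preserved by the generators of $\cH_J$, and $Y\otimes\mathcal P\ne0$. Hence $Y\otimes\cH_J\ne0$. This proves \eqref{eq:claim}.

Let $C$ be the cone of $N\to\cH_J\otimes N$. By Lemma~\ref{lem:flat}, $\cH_J\otimes C=0$. By \eqref{eq:claim} and flatness, $Y\otimes C=0$ for every finite-length $Y$ with $Y\otimes\cH_J=0$. For an arbitrary finite-length $Y$, this applies to the kernel and cokernel of $Y\to Y\otimes\cH_J$, so $Y\otimes C\cong Y\otimes\cH_J\otimes C=0$. Taking $Y$ to be a fiber of $\cH_J^0$, we find that the fiber of $C$ at every point of $E^n/W_J$ vanishes. So $C=0$, and Proposition~\ref{prop:embed} applies.
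\end{proof}

The last step is generation.

\begin{prop}\label{prop:gen}
If $G\in D_\epsilon$ and $R_gG=R_{g-2}G=0$ $($where $R_{-1}=0)$, then $G=0$.
\end{prop}

\begin{proof}
Let $F_x$ be the equation at a geometric point $x$ of $\cM$, and let $K_x=\RHom(F_x,F)$, a perfect complex on $\cM$. Since $F_x$ is compact,
\[
\RG(\cM,G\otimes\Sym^nK_x)=\RHom_{\cH_n^0}(F_x^{\boxtimes n},R_nG),
\]
and this vanishes for $n=g$ and $n=g-2$. So if $C_x$ is the cone of $\eta\colon\Sym^{g-2}K_x[-2]\to\Sym^gK_x$, then $\RG(\cM,G\otimes C_x)=0$. By Proposition~\ref{prop:pf}(b), $C_x$ is supported at $x$ and has nonzero fiber there. The complex $G\otimes C_x$ has even weight and is supported at a point, so it is $0$. Taking its fiber at $x$ shows that the fiber of $G$ at $x$ vanishes. As $x$ was arbitrary, $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Full faithfulness and semiorthogonality follow from Proposition~\ref{prop:orth} by adjunction.

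For the filtration in (a), let $G\in D_\epsilon$ be nonzero. By Proposition~\ref{prop:gen}, there is a least $n\le g$ with $R_nG\ne0$, and $n\equiv g\pmod2$ by weight. By Proposition~\ref{prop:first}, $R_nG\in D(\cH_n)$. By Proposition~\ref{prop:orth}, the cone of $L_nR_nG\to G$ is killed by $R_{n'}$ for all $n'\le n$. We replace $G$ by this cone and repeat. After at most the step $n=g$, what remains is $0$.

For (b), the last step of this argument is valid for every $q$. It shows that $L_gD(\cH_g)$ consists of the objects of $D_\epsilon$ killed by $R_n$ for all $n<g$. This is the right orthogonal of the localizing subcategory generated by the objects $L_nN$, with $n<g$, $n\equiv g\pmod2$ and $N\in D(\cH_n^0)$ compact. These objects are compact because $R_n$ is continuous. Hence $D(\cH_g)$ is equivalent to the Verdier quotient by that subcategory, and the quotient functor is left adjoint to $L_g$. It preserves compact objects because $L_g$ is continuous. Finally, if $\sO_F\in D_\epsilon$ is the skyscraper sheaf at $F$, then
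\[
\RHom(\sO_F,L_gN)=(L_gN)|_F[-2g]=\RHom_{\cH_g}(\operatorname{Aut}_F,N),
\]
so the left adjoint takes $\sO_F$ to $\operatorname{Aut}_F$.
\end{proof}

\begin{rem}
The isomorphism $N\cong\RG(\cM,F^{\boxtimes n}\otimes L_nN)$ of Proposition~\ref{prop:orth} is an inversion formula for the spectral transform. It expresses every module over $\cH_n$ as an integral of symmetric powers of second-order equations. For $g=1$ the decomposition has a single piece, and we recover an equivalence $D(\cH)\cong D(M)$ of the kind constructed in \cite{R2}.
\end{rem}

\end{document}
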